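\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Polynomial unique continuation and power-law energy decay\\ for almost every localized defect}
\author{Claude}
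\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A localized defect in a wave-carrying medium can hold energy for a very long time. When rays are trapped, the lifetime of a mode may be exponentially large in its frequency, and for this reason the optimal general bound on the decay of local energy is logarithmic. We prove that this behavior is exceptional among media of finite smoothness. Let $d\ge2$ and let $r$ be any sufficiently large integer. For almost every localized $C^r$ perturbation of the wave speed in $\RR^d$, the truncated resolvent is polynomially bounded at all large real frequencies, the resonances approach the real axis at most polynomially, and the local energy decays like a power of time. No assumption is made on the rays, and the exponents depend only on $d$ and $r$. These results follow from a unique continuation estimate, valid for almost every wave speed on a period cell or on any closed manifold, in which the usual exponential constant is replaced by a polynomial one. The same estimate gives polynomial lower bounds for all eigenfunctions on every open set, and power-law decay of damped waves for every nontrivial damping. The proof shows that the roughness of the medium scatters each mode into any given region in at most two steps. A bound on the clustering of eigenvalues prevents other modes from cancelling the scattered wave.
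\end{abstract}

\section{Introduction}

Waves in an unbounded medium tend to leave every bounded region, and a localized defect works against this tendency. Duch\^ene, Vuki\'cevi\'c and Weinstein \cite{DVW} described the states bound by a weak defect in a one-dimensional periodic structure. They closed by asking about the resolvent and the decay of local energy in the presence of a defect, and about higher dimensions. Behind these questions lies a general one: for how long can a localized structure retain the energy of a wave?

We study this question for the acoustic wave equation
\begin{equation}\label{wave}
n(x)\,\partial_t^2u=\Delta u,\qquad x\in\RR^d,\quad d\ge2,
\end{equation}
where $n>0$ and $n=1$ outside a bounded set. The structure is otherwise arbitrary. For example, it may be a finite piece of a crystal containing defects. All of its modes leak, and their lifetimes are governed by the outgoing resolvent $\cR(\omega)=(-\Delta-\omega^2n)^{-1}$ and its poles, the \emph{resonances}.

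In dimension $d\ge2$ the main difficulty lies at high frequency, because rays can be trapped. By a theorem of Burq \cite{Burq}, for every compactly supported cutoff $\zeta$,
\begin{equation}\label{burq}
\|\zeta\cR(\omega)\zeta\|\le e^{C|\omega|},\qquad \omega\in\RR,\ |\omega|\ge1,
\end{equation}
and the local energy of localized data with one extra derivative is $O((\log t)^{-2})$. Both bounds are attained by radial media \cite{Ralston71}. The exponential in \eqref{burq} is the cost of unique continuation. The same cost appears on a closed manifold, where a normalized eigenfunction of frequency $\omega$ has norm at least $e^{-C\omega}$ on each open set \cite{DF}, and in general no more.

In this paper we show that for almost every coefficient of class $C^r$, with $r_0(d)\le r<\infty$, these exponentials can be replaced by powers. ``Almost every'' means that an arbitrarily small random perturbation of \emph{any} given medium has the stated properties with probability one. Precise statements are in Theorems \ref{thm:UC} and \ref{thm:decay}. In summary, with an exponent $N\le C_dr$:
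\begin{enumerate}
\item On a period cell, or on any closed connected manifold, every normalized mode of frequency $\omega\ge1$ has norm at least $c_U\,\omega^{-N}$ on every nonempty open set $U$.
\item For \eqref{wave}, $\|\zeta\cR(\omega)\zeta\|\le C|\omega|^N$ at \emph{every} real frequency with $|\omega|\ge1$, and high-frequency resonances satisfy $|\Im\omega|\ge c|\omega|^{-N}$.
\item The local energy of localized data with one extra derivative is $O(t^{-1/N})$.
\end{enumerate}

\begin{Remark}
The perturbation does not act by removing the trapping. A nondegenerate elliptic periodic ray persists under small changes of $n$, so there are open sets of media all of which have such a ray. Our results apply to almost every member of such a set.
\end{Remark}

\begin{Remark}
Finite smoothness is essential to the mechanism. A $C^\infty$ medium with a nonresonant stable periodic ray has localized quasimodes with error $O(\omega^{-\infty})$ \cite{Ralston76}, so it satisfies no polynomial resolvent bound.
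\end{Remark}

\subsection{Previous related work}
Exponential bounds which hold without geometric assumptions are due to Donnelly and Fefferman \cite{DF} for eigenfunctions, Lebeau \cite{Lebeau} for damped waves, and Burq \cite{Burq} for scattering. Shapiro \cite{Shapiro} treats \eqref{wave} with Lipschitz coefficients. Much better bounds are known under dynamical hypotheses, such as nontrapping \cite{DZ}, a thin hyperbolic trapped set \cite{NZ}, or an Anosov flow on a surface \cite{DJN}. These hypotheses exclude stable periodic rays.

The closest earlier result that we know is due to Lafontaine, Spence and Wunsch \cite{LSW}. For arbitrary trapping, they bound the resolvent polynomially outside a set of frequencies of small measure. The excluded frequencies are those of the long-lived resonances, so that result gives no bound on lifetimes and no rate of decay. We exclude a null set of media instead, and keep all frequencies.

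Long-lived resonances of finite periodic structures are studied in \cite{OW,LMW}, and dispersion in one-dimensional crystals in \cite{Cuccagna}. Qualitative genericity theorems obtained by varying a coefficient include \cite{Uhlenbeck} for eigenfunctions, \cite{AHS} for embedded eigenvalues, and \cite{TY} for band edges. In optics it is well known that scattering by inhomogeneities limits the lifetime of whispering gallery modes \cite{GSI}. Our results can be read as a rigorous and general form of that principle.

Several ideas in the proof are borrowed. Combining spectral averaging with interlacing is the method of Combes, Germinet and Klein \cite{CGK} for Minami's estimate \cite{Minami}; see \cite{HK} for perturbations of higher rank. The principle that a random quantity is unlikely to be small unless its derivatives are small underlies Norris's lemma \cite{Norris}. Propagation of singularities with rough coefficients goes back to Bony \cite{Bony}.

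\subsection{Outline, remarks on the proof and future directions}
Section \ref{sec:prelim} collects background material and Section \ref{sec:results} states the results. Section \ref{sec:key} contains the main technical estimates. The two theorems are proved in Sections \ref{sec:UC} and \ref{sec:decay}. Appendix \ref{app} proves a propagation estimate for $C^r$ coefficients.

The strategy is as follows. Suppose that a mode $\phi$ of wavelength $h$ is extremely small on an open set $U$. Outside an unlikely event, its derivatives with respect to the coefficient are then small on $U$ as well. Such a derivative is the wave scattered out of $\phi$ by an inhomogeneity. If the inhomogeneity lies on a ray with both ends in $U$, the scattered wave should be seen at one of the two ends. So $\phi$ should be small along all such rays. By Poincar\'e recurrence, two steps of this kind reach every point, which contradicts the normalization of $\phi$.

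The difficulty is that geometric optics in a $C^r$ medium is accurate only to order $h^r$. Modes with eigenvalues within a relative distance of about $h^r$ may therefore cancel the scattered wave, and we cannot exclude such modes. We use components of the randomness of wavelength slightly longer than $h$, which are much larger than $h^r$, to show that there are fewer than $h^{-1/8}$ of them. We then place about $h^{-1/8}$ small scatterers, with strengths chosen so that none of these modes is excited.

We leave the following questions open.
\begin{enumerate}
\item What is the best exponent, and how small may $r$ be? We have optimized neither.
\item Does \eqref{wave} have power-law decay in almost every \emph{infinite} crystal with a defect? In that setting we prove only the bound on confinement in Corollary \ref{cor:defect}.
\item Do the results hold for almost every $C^r$ obstacle, or for Maxwell's equations?
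\end{enumerate}

\subsection{Definitions and notation}
$M$ is a closed connected smooth Riemannian manifold of dimension $d\ge2$, with metric $g$ and Laplacian $\Delta$. We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_U$ for the norm of $L^2(U)$. In $\RR^d$, $B_\rho=\{|x|<\rho\}$.

$C_d$ denotes constants which depend only on $d$. The integer $r$ satisfies $r\ge r_0(d)$, where $r_0(d)$ is large compared with the finitely many such constants that occur. The constants $c$ and $C$, and those implied by $\lesssim$, $\approx$ and $O(\cdot)$, may depend on all fixed data, including $r$. They do not depend on the frequency or on the index of an eigenvalue. $O(h^\infty)$ means $O(h^A)$ for every $A$.

\section{Mathematical preliminaries}\label{sec:prelim}

Fix $\chi\in C^\infty(M)$ with $\chi\ge0$, and put $\Omega=\{\chi>0\}$. We consider positive coefficients
\[
n=1+\chi q,\qquad q\in C^r(M;\RR),
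\]
and assume that
\begin{equation}\label{G}
\text{every complete geodesic of $g$ meets $\Omega$.}
\end{equation}
The main case is $\chi\equiv1$, where $n$ is arbitrary and \eqref{G} is automatic. A general $\chi$ is needed for the application to \eqref{wave}.

\subsection{Modes and their variation}
Let $0=\lambda_0<\lambda_1\le\cdots$ and the real functions $\phi_j$ solve
\[
-\Delta\phi_j=\lambda_jn\phi_j,\qquad \int n\phi_j\phi_l=\delta_{jl}.
\]
The min-max principle and Weyl's law give $\lambda_j\approx j^{2/d}$. If $u$ is a combination of modes with $\lambda_l\lesssim R^2$, $R\ge1$, then elliptic regularity and Sobolev embedding give
\begin{equation}\label{bern}
\|u\|_{C^s}\lesssim R^{s+d}\|u\|,\qquad 0\le s\le r-d-1.
\end{equation}

Let $\lambda=\lambda_j>0$ be simple, let $\phi=\phi_j$, and replace $q$ by $q+sW$. Write $\partial_W$ for the derivative in $s$. Differentiating the equation and the normalization gives
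\begin{align}
\partial_W\log\lambda&=-\int\chi W\phi^2,\label{dlambda}\\
\partial_W\phi&=\sum_{l\ne j}\frac{\lambda}{\lambda_l-\lambda}\Big(\int\chi W\phi\,\phi_l\Big)\phi_l-\frac12\Big(\int\chi W\phi^2\Big)\phi.\label{dphi}
\end{align}
Suppose that $|\lambda_l-\lambda|\ge\delta\lambda$ for all $l\ne j$. A Neumann series for $(-\Delta-z(n+s\chi W))^{-1}$ on the circle $|z-\lambda|=\delta\lambda/2$ shows that, for $|s|\le c\delta/\|W\|_\infty$, the eigenvalue stays simple and $\phi$ is analytic in $s$ and bounded in $L^2$. After decreasing $c$, Cauchy's estimate gives in this range
\begin{equation}\label{cauchy}
\|\partial_W^k\phi\|\lesssim(\|W\|_\infty/\delta)^k,\qquad k=1,2.
\end{equation}

\subsection{Random coefficients}\label{sec:random}
Let $(e_i)_{i\ge0}$ be a real orthonormal basis of $L^2(M)$ with $-\Delta e_i=\mu_i^2e_i$ and $0=\mu_0<\mu_1\le\cdots$. Fix any $\varepsilon_0>0$. Let $X_i$ be independent random variables, uniformly distributed on $[-\sigma_i,\sigma_i]$, where
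\[
\sigma_i=\varepsilon_0(1+\mu_i)^{-r-3d}.
\]
Since $\|e_i\|_{C^r}\lesssim(1+\mu_i)^{r+d}$, the series $\sum X_ie_i$ converges absolutely in $C^r$. It ranges over a compact set of diameter $O(\varepsilon_0)$.

\begin{Definition}\label{def:ae}
A property holds for \emph{almost every} $q\in C^r$ if, for every $q_0\in C^r$, it holds for
$q=q_0+\sum_iX_ie_i$ almost surely on the event that $n$ is everywhere positive. On $\RR^d$, with $\supp\chi\subset B_\rho$, we use the same definition with $M=\RR^d/(8\rho\ZZ)^d$ and the trigonometric basis.
\end{Definition}

Such a property is prevalent in the sense of \cite{HSY} among the positive coefficients.

\medskip\noindent\emph{Localization.} It is enough to prove an almost sure statement near each $q_*$ in the support of the law for which $n_*=1+\chi q_*>0$. Let $\cN$ be any open $C^r$ neighborhood of $q_*$. By restricting finitely many $X_i$ to subintervals we obtain a compact \emph{box} $\{X_i\in I_i\text{ for all }i\}$ which lies in $\cN$ and is a neighborhood of $q_*$ in the support. Countably many such boxes cover the event $n>0$. Conditionally on a box, the $X_i$ are independent and uniform on intervals with
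\begin{equation}\label{intervals}
|I_i|\gtrsim(1+\mu_i)^{-r-3d}.
\end{equation}
Below, $\PP$ and $\EE$ refer to such a conditional law. The neighborhood $\cN$ is taken so small that the finitely many deterministic estimates we use hold uniformly on it.

\subsection{Rays and propagation}
For $0<h\le1$ let
\[
P=-h^2\Delta-n,\qquad p(x,\xi)=|\xi|_g^2-n(x).
\]
Let $\Phi_t$ be the Hamiltonian flow of $p$. A \emph{ray} is the projection $x(t)$ of a trajectory in the compact hypersurface $\{p=0\}$. Up to parametrization, the rays are the geodesics of the metric $ng$. We write $\Op(a)$ for a semiclassical quantization built from the left quantization in charts \cite{Zworski}.

Fix $n_*$. For open sets $U,Y\subset M$, let $\cO(U,Y)\subset T^*M$ be the open set of points whose trajectory, for the coefficient $n_*$, lies over $U$ at some time $T\in\RR$ and lies over $Y$ at all times from $0$ to $T$.

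\begin{Lemma}\label{lem:prop}
Let $a\in C_c^\infty(\cO(U,Y))$. Uniformly for $n$ in a $C^r$ neighborhood of $n_*$ and $v\in H^2(M)$,
\begin{equation}\label{prop}
\|\Op(a)v\|\lesssim\|v\|_U+h^{-1}\|Pv\|_Y+h^{r-d-1}\|v\|.
\end{equation}
If every ray of $n_*$ meets $U$, then, for $n$ near $n_*$ and small $h$,
\begin{equation}\label{control}
\|v\|\lesssim\|v\|_U+h^{-1}\|Pv\|.
\end{equation}
\end{Lemma}

The proof is in Appendix \ref{app}. It will matter that the power of $h$ in the remainder of \eqref{prop} is $r-C_d$, and not merely a fraction of $r$.

Where $\chi=0$ we have $n_*=1$ and $dn_*=0$. A ray avoiding $\Omega$ would therefore be a geodesic of $g$, contrary to \eqref{G}. By compactness of $\{p=0\}$, all rays meet the interior of some compact set $\cK_0\subset\Omega$. Thus \eqref{control}, with $h=\lambda_j^{-1/2}$, gives
\begin{equation}\label{mass}
\|\phi_j\|_{\cK_0}\gtrsim1\qquad\text{for large $j$ and $n$ near $n_*$.}
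\end{equation}

\section{Polynomial bounds for almost every medium; main results}\label{sec:results}

Our first result concerns a closed manifold, for instance the period cell of a crystal.

\begin{Theorem}[Unique continuation]\label{thm:UC}
Assume \eqref{G}. Let $r\ge r_0(d)$ and $N=200\,d\,r$. For almost every $q\in C^r(M)$, the coefficient $n=1+\chi q$ has the following property. For every nonempty open set $U\subset M$ there is $C$ such that
\begin{equation}\label{UC}
\|u\|\le C\omega^N\big(\|(\Delta+\omega^2n)u\|+\|u\|_U\big),\qquad \omega\ge1,\quad u\in H^2(M).
\end{equation}
In particular, $\|\phi_j\|_U\ge c\,(1+\lambda_j)^{-N/2}$ for all $j$.
\end{Theorem}

When $d=2$, $n^{-1}\Delta$ is the Laplace--Beltrami operator of $ng$. The theorem therefore applies to the eigenfunctions of almost every $C^r$ metric in each smooth conformal class on a surface.

The next consequence is local, and applies to defects in infinite periodic structures.

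\begin{Corollary}[Confinement by a defect]\label{cor:defect}
Let $n_{\rm per}\in C^r(\RR^d)$ be periodic. Let $D\subset\RR^d$ be bounded and open, and let $0\le\chi\in C_c^\infty(\RR^d)$ equal $1$ near $\overline D$. For almost every $q$, the coefficient $n=n_{\rm per}+\chi q$ satisfies, for each compact $\cK\subset D$,
\[
\|u\|_{\cK}\le C\omega^{N+1}\big(\|(\Delta+\omega^2n)u\|_D+\|u\|_{D\setminus\cK}\big),\qquad\omega\ge1,\quad u\in H^2(D).
\]
Thus every normalized defect mode of frequency $\omega\ge1$ has norm at least $c\,\omega^{-N-1}$ outside $\cK$.
\end{Corollary}

\begin{Corollary}[Damped waves]\label{cor:damped}
Let $n$ satisfy the conclusion of Theorem \ref{thm:UC}. For every continuous $b\ge0$ on $M$ with $b\not\equiv0$, the solutions of $n\partial_t^2u-\Delta u+b\,\partial_tu=0$ satisfy, for $t\ge0$,
\[
\|\nabla u(t)\|^2+\|\partial_tu(t)\|^2\le C(1+t)^{-1/(N+1)}\big(\|u(0)\|_{H^2}^2+\|\partial_tu(0)\|_{H^1}^2\big).
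\]
\end{Corollary}

Our second theorem concerns \eqref{wave}. The resolvent $\cR(\omega)$ is defined for $\Im\omega>0$, and is continued meromorphically across $\RR\setminus\{0\}$ as a map from $L^2_{\rm comp}$ to $H^2_{\rm loc}$.

\begin{Theorem}[Resonances and energy decay]\label{thm:decay}
Let $d\ge2$, $r\ge r_0(d)$ and $0\le\chi\in C_c^\infty(\RR^d)$. There is an exponent $N_1=C_dr$ such that, for almost every $q\in C^r$, the following hold for $n=1+\chi q$ and every ball $B$.
\begin{enumerate}
\item $\|\cR(\omega)\|_{L^2(B)\to H^1(B)}\le C|\omega|^{N_1}$ for all real $\omega$ with $|\omega|\ge1$.
\item There are no resonances with $|\Re\omega|\ge1$ and $|\Im\omega|\le c|\omega|^{-N_1}$.
\item If $u$ solves \eqref{wave} with data $(u_0,u_1)\in H^2\times H^1$ supported in $B$, then
\[
\int_B\big(|\nabla u(t)|^2+n|\partial_tu(t)|^2\big)\,dx\le C(1+|t|)^{-1/N_1}\big(\|u_0\|_{H^2}^2+\|u_1\|_{H^1}^2\big).
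\]
\end{enumerate}
The constants $c,C>0$ depend on $n$ and $B$.
\end{Theorem}

\begin{Remark}
Every positive $C^r$ function equal to $1$ outside a bounded set has the form $1+\chi q_0$. So the theorem applies to arbitrarily small random perturbations of any such medium, whatever its size and contrast. By \cite{Ralston71}, the exceptional null set cannot be removed.
\end{Remark}

\section{Key general technical results}\label{sec:key}

Throughout this section $q_*$ is fixed, and rays are those of $n_*$.

\subsection{Rays with both ends in an open set}
For an open set $U\subset M$, let $U'$ be the set of points $y$ for which there is a ray segment $x(t)$, $t_-\le t\le t_+$, with $t_-<0<t_+$, such that
\begin{equation}\label{chord}
x(t_\pm)\in U,\qquad x(0)=y,\qquad x(t)\ne y\ \text{ for }t\ne0.
\end{equation}

\begin{Lemma}\label{lem:geom}
The set $U'$ is open. If $U\ne\emptyset$, then $U'$ is dense in $M$. If $U$ is dense in a neighborhood of $y$, then $y\in U'$.
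\end{Lemma}

\begin{proof}
Conditions \eqref{chord} persist when the initial point of the trajectory moves slightly. For small $|t|$ this holds because short rays are embedded, and for the remaining $t$ by continuity. So $U'$ is open.

Let $O$ be open and nonempty. Some geodesic of $n_*g$ joins $U$ to $O$. Hence there is a nonempty open set of points of $\{p=0\}$ over $U$ whose trajectories lie over $O$ at a fixed positive time. By Poincar\'e recurrence, one of them later returns to $U$. This gives a ray segment through $O$ with both ends in $U$. If the ray is periodic, we can choose the segment shorter than its least period, because $U$ is open. The segment is then injective in phase space.

At a double point $x(t)=x(t')$, $t\ne t'$, the two velocities have the same length and are not equal. They are not opposite either, since time reversal would then force the velocity at $(t+t')/2$ to vanish. So they are linearly independent. It follows that such pairs $(t,t')$ are isolated, and they stay away from the diagonal. There are therefore finitely many, and the segment contains a point of $O$ which it visits only once. That point lies in $U'$.

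For the last assertion, use the exponential map of $n_*g$ at $y$. The set $\exp_y^{-1}(U)$ is open and dense in a small ball about $0$, so it contains a pair $\pm v$ with $v\ne0$ in that ball.
\end{proof}

The next lemma says that a source located near a point of $U'$ is detected in $U$.

\begin{Lemma}\label{lem:beam}
Let $y_*\in U'$. There are arbitrarily small coordinate balls $B\Subset B_*$ centered at $y_*$ such that the following holds for $n$ near $n_*$ and $y\in B$. The ellipsoid $\{\xi:p(y,\xi)=0\}$ contains a cap of fixed size such that, for each $\xi$ in the cap, there is a function $w$ with
\begin{equation}\label{w-local}
w(x)=e^{i\xi\cdot(x-y)/h}+O\big(h+|x-y|^2/h\big),\qquad x\in B_*,
\end{equation}
and with the property that, whenever $Pv=f$ and $\supp f\subset B_*$,
\begin{equation}\label{w-test}
\Big|\int f\,\overline w\Big|\lesssim\|v\|_U+h^{d+1}\|f\|+h^{r-C_d}\|v\|.
\end{equation}
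\end{Lemma}

\begin{proof}
Let $(x(t),\xi(t))$ be a trajectory as in \eqref{chord}. Choose coordinates with $y_*=0$ and $\dot x_1(0)>0$. For $(y,\xi)\in\{p=0\}$ near $(0,\xi(0))$, the method of characteristics solves
\[
p(x,dS)=0,\qquad S=\xi\cdot(x-y)\ \text{ on }\{x_1=y_1\},\qquad dS(y)=\xi,
\]
in a fixed neighborhood of $0$. For any amplitude $b$,
\[
P(e^{iS/h}b)=-e^{iS/h}\big(ih(2\nabla S\cdot\nabla b+b\,\Delta S)+h^2\Delta b\big).
\]
Solve the resulting transport equations for $b=\sum_{l=0}^dh^lb_l$. On $\{x_1=y_1\}$ take $b_0$ to be a bump of small fixed radius $\varepsilon$ with $b_0(y)=1$, and take $b_l=0$ for $l\ge1$. Each equation costs a bounded number of derivatives, so $S$ and the $b_l$ are bounded in $C^{r-C_d}$.

Fix a small $\tau>0$, chosen before $\varepsilon$, and a cutoff $\zeta$ equal to $1$ on $[-\tau,\tau]$ and supported in $(-2\tau,2\tau)$. Put $w=\zeta(x_1)e^{iS/h}b$. Taylor's formula gives \eqref{w-local}, and
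\[
Pw=e^{iS/h}\big(\beta_++\beta_-+h^{d+2}\beta_0\big),
\]
where the amplitudes are bounded in $C^{r-C_d}$ and $\beta_\pm$ is supported in $\{\tau\le\pm x_1\le2\tau\}$.

If $\varepsilon$ is small, $(y,\xi)$ is close to $(0,\xi(0))$, and $n$ is close to $n_*$, then the graph of $dS$ over $\supp\beta_\pm$ lies close to a compact piece of the trajectory on which $\pm t>0$. By \eqref{chord}, that piece flows to $U$, forward or backward respectively, without passing over $y_*$. It therefore lies in $\cO(U,M\setminus\overline{B_*})$ if $B_*$ is small. Likewise, the graph over $\supp\beta_0$ lies close to a compact subset of $\cO(U,M)$. So we can fix symbols
\[
a_\pm\in C_c^\infty\big(\cO(U,M\setminus\overline{B_*})\big),\qquad a_0\in C_c^\infty\big(\cO(U,M)\big),
\]
equal to $1$ near the respective graphs for all $(y,\xi,n)$ under consideration. Integrating by parts $r-C_d$ times in the Fourier transform gives
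\[
\|(1-\Op(a_\bullet)^*)(e^{iS/h}\beta_\bullet)\|\lesssim h^{r-C_d},\qquad\bullet\in\{+,-,0\}.
\]
Since $\int f\overline w=\int v\,\overline{Pw}$, we obtain
\[
\Big|\int f\overline w\Big|\lesssim\|\Op(a_+)v\|+\|\Op(a_-)v\|+h^{d+2}\|\Op(a_0)v\|+h^{r-C_d}\|v\|.
\]
Apply \eqref{prop} to the three operators, using $f=0$ outside $B_*$ for the first two. This proves \eqref{w-test}.
\end{proof}

\subsection{Scattering out of a mode}

Put $\kappa=1/(80d)$.

\begin{Definition}\label{def:spaced}
The eigenvalue $\lambda=\lambda_j=h^{-2}$ is \emph{well spaced} if
\begin{itemize}
\item[(S1)] $|\lambda_l-\lambda|\ge h^{5dr}\lambda$ for all $l\ne j$;
\item[(S2)] fewer than $\lfloor h^{-1/8}\rfloor$ indices $l$ satisfy $|\lambda_l-\lambda|<h^{(1-\kappa)r}\lambda$.
\end{itemize}
\end{Definition}

The following deterministic estimate is the central step.

\begin{Proposition}\label{prop:scatter}
Let $U$ be open and let $\cK\subset U'\cap\Omega$ be compact. There is a neighborhood of $q_*$ on which, for each $A>0$, every sufficiently large well spaced eigenvalue $h^{-2}$ and its mode $\phi$ satisfy
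\begin{equation}\label{scatter}
\sup_{\cK}|\phi|\lesssim h^{-6d}\max_{\mu_i\le h^{-3}}\|\partial_{e_i}\phi\|_U+h^A.
\end{equation}
\end{Proposition}

\begin{proof}
By compactness it suffices to bound $|\phi(y)|$ for $y$ in a ball $B$ given by Lemma \ref{lem:beam}. We take $B_*$ so small that $\overline{B_*}\subset\Omega$ and every ray leaves $\overline{B_*}$. We may assume that $|\phi(y)|\ge h^A$. Put $K=\lfloor h^{-1/8}\rfloor$.

\medskip\noindent\emph{Step 1: many points at which $\phi$ is not small.}
Let $2h\le s\le K^3h$. Let $\zeta$ be a cutoff which equals $1$ for $|x-y|\le s$, vanishes for $|x-y|\ge s+h$, and has $k$-th derivatives $O(h^{-k})$. Apply \eqref{control} to $\zeta\phi$, with the open set $M\setminus\overline{B_*}$. Together with interior elliptic estimates on balls of radius $h$, this gives
\[
h^{d/2}|\phi(y)|\lesssim\|\zeta\phi\|\lesssim h^{-1}\|[h^2\Delta,\zeta]\phi\|\lesssim h^{-1}\sup_{s-h\le|x-y|\le s+2h}|\phi|.
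\]
So there is a point at distance $s+O(h)$ from $y$ at which $|\phi|\gtrsim h^d|\phi(y)|$.

If $|\phi|$ is more than twice as large somewhere within distance $h$ of this point, move there and repeat. Since $\|\phi\|_\infty\lesssim h^{-d}$ and $|\phi(y)|\ge h^A$, the process stops after $O(\log(1/h))$ moves. Taking $s=\nu K^2h$ for $\nu=1,\dots,K$, we obtain points $y_\nu$ with
\begin{equation}\label{points}
|y_\nu-y|\lesssim K^3h,\qquad|y_\nu-y_{\nu'}|\gtrsim K^2h\,|\nu-\nu'|,\qquad|\phi(y_\nu)|\gtrsim h^d|\phi(y)|.
\end{equation}
Moreover $|\phi|\le2|\phi(y_\nu)|$ on the ball of radius $h$ about $y_\nu$. By the interior gradient estimate, $\phi=\phi(y_\nu)(1+O(h))$ on the ball of radius $h^2$ about $y_\nu$.

\medskip\noindent\emph{Step 2: a perturbation which excites no nearby mode.}
Let $\eta_\nu(x)=\eta((x-y_\nu)/h^2)$, where $\eta\ge0$ is a fixed nonzero smooth bump supported in the unit ball. Put
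\[
W_\nu=\frac{\eta_\nu}{\int\chi\phi\,\eta_\nu},\qquad f_\nu=\chi W_\nu\phi.
\]
The $f_\nu$ are probability densities with disjoint supports, and $\|f_\nu\|\lesssim h^{-d}$. By (S2) there is a unit vector $(c_\nu)\in\RR^K$ such that $f=\sum c_\nu f_\nu$ satisfies
\[
\int f\phi_l=0\qquad\text{whenever }|\lambda_l-\lambda|<h^{(1-\kappa)r}\lambda.
\]
This includes the condition $\int f\phi=0$. Let $W=\sum c_\nu W_\nu$ and $v=\partial_W\phi$. Formula \eqref{dphi} gives
\[
Pv=f,\qquad\|f\|\lesssim h^{-d},\qquad\|v\|\lesssim h^{-(1-\kappa)r-d}.
\]
Since $r\ge r_0(d)$, estimate \eqref{w-test} becomes
\begin{equation}\label{upper}
\Big|\int f\overline w\Big|\lesssim\|v\|_U+h+h^{\kappa r-C_d}\lesssim\|v\|_U+h.
\end{equation}

\medskip\noindent\emph{Step 3: the source radiates in a detected direction.}
By \eqref{w-local} and \eqref{points},
\[
\int f\overline w=\sum_\nu c_\nu e^{-i\xi\cdot(y_\nu-y)/h}+O(K^{1/2}K^6h),
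\]
and the error is $O(h^{3/16})$. Average the squared modulus of the sum over $\xi$, against a smooth probability density supported in the cap. The ellipsoid has positive curvature, so the Fourier transform of this measure is $O(|z|^{-(d-1)/2})$, and hence $O(|z|^{-1/2})$, as $|z|\to\infty$. By \eqref{points}, the off-diagonal terms contribute at most a constant times
\[
\max_\nu\sum_{\nu'\ne\nu}\big(K^2|\nu-\nu'|\big)^{-1/2}\lesssim K^{-1/2}.
\]
The diagonal terms contribute $1$. Hence $|\int f\overline w|\ge1/2$ for some $\xi$, and \eqref{upper} gives
\begin{equation}\label{seen}
\|\partial_W\phi\|_U\gtrsim1.
\end{equation}

\medskip\noindent\emph{Step 4: expansion in the basis.}
By \eqref{points}, $\|W\|_{C^s}\lesssim h^{-3d-2s}|\phi(y)|^{-1}$ for every $s$. So the part of $W$ in the span of the $e_i$ with $\mu_i>h^{-3}$ is $O(h^\infty)$ in $L^\infty$. By (S1) and \eqref{cauchy}, it contributes $O(h^\infty)$ to $\partial_W\phi$. The remaining part has $O(h^{-3d})$ coefficients, each of size $O(h^{-3d}|\phi(y)|^{-1})$. Since $\partial_W\phi$ is linear in $W$, \eqref{seen} implies \eqref{scatter}.
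\end{proof}

\subsection{Spacing of the eigenvalues}

\begin{Proposition}\label{prop:spacing}
Almost surely, all but finitely many eigenvalues are well spaced.
\end{Proposition}

Both (S1) and (S2) come from the following lemma. From now on $R=j^{1/d}$, so that $\lambda_j^{-1/2}\approx R^{-1}$.

\begin{Lemma}\label{lem:minami}
Fix $0<\alpha<\beta$, and put $\ell=R^{-\alpha}$ and $\Theta=R^\beta$. Let $1\le m\le j$. Suppose that, for each $q\in\cN$ and each ball $B$ of radius $2\ell$, the span of $\phi_0,\dots,\phi_{j+m}$ has a subspace of codimension at most $m$ on which
\begin{equation}\label{lowrank}
\sup_B|u|\lesssim R^{-d}\|u\|.
\end{equation}
Then, with $\delta=\ell^{2d}R^{-4d}\Theta^{-r-4d}$,
\[
\PP\big(\log\lambda_{j+m}-\log\lambda_j<\delta\big)\lesssim j^{-2}.
\]
\end{Lemma}

\begin{proof}
We may assume that $j$ is large. Call $q$ \emph{bad} if $\log\lambda_{j+m}-\log\lambda_j<\delta$. Put
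\[
\varepsilon=\ell^dR^{-2d},\qquad s_0=\varepsilon\,\Theta^{-r-4d},\qquad\text{so that }\delta=s_0\varepsilon.
\]
Cover $M$ by $O(\ell^{-d})$ balls of radius $\ell$. For each of them take a bump $0\le\eta\le1$ at scale $\ell$, equal to $1$ on the ball and supported in its double. Since $\beta>\alpha$, the projection of $\eta$ onto the $e_i$ with $\mu_i\le\Theta$ differs from $\eta$ by $O(R^{-\infty})$ in $L^\infty$. Let $W$ be this projection plus the constant $\varepsilon$. Then
\[
\eta\le W\le\eta+2\varepsilon.
\]
Let $\varrho_q$ be the average of $\phi^2$ over a basis of the eigenspace of $\lambda_j$ which is orthonormal in $L^2(n\,dx)$. Define
\[
F_W(q)=\mathbf 1_{\{q\text{ bad}\}}\int\chi W\varrho_q.
\]
Then $0\le F_W\lesssim1$. The functions $W$ sum to at least $1$, so \eqref{mass} gives
\begin{equation}\label{sumF}
\PP(q\text{ bad})\lesssim\sum_W\EE F_W(q).
\end{equation}

Fix one $W$, and let $q_s=q-sW$ and $n_s=1+\chi q_s$ for $0\le s\le s_0$. These $q_s$ lie in $\cN$, because the box is compact and $s_0\|W\|_{C^r}\to0$. The function $\log\lambda_j(q_s)$ is Lipschitz and nondecreasing. By Rellich's theorem the eigenvalues lie on analytic branches. Except at finitely many $s$, the branches through $\lambda_j(q_s)$ coincide identically. Formula \eqref{dlambda}, applied along these branches, gives
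\[
\frac d{ds}\log\lambda_j(q_s)=\int\chi W\varrho_{q_s}\qquad\text{for almost every }s.
\]

Apply the hypothesis to $q_s$. It gives a space of dimension at least $j+1$ on which
\[
\int|\nabla u|^2\le\lambda_{j+m}(q_s)\int n_su^2,\qquad\int\chi Wu^2\lesssim\varepsilon\int n_su^2.
\]
Use this space in the min-max principle for $q_{s_0}$. We obtain the approximate interlacing inequality
\[
\log\lambda_j(q_{s_0})\le\log\lambda_{j+m}(q_s)+Cs_0\varepsilon.
\]
Thus, after any bad value of $s$, the function $\log\lambda_j$ can increase by at most $\delta+Cs_0\varepsilon$. Consequently
\begin{equation}\label{avg}
\frac1{s_0}\int_0^{s_0}F_W(q_s)\,ds\lesssim\varepsilon.
\end{equation}

Passing from $q$ to $q_s$ shifts $O(\Theta^d)$ of the variables $X_i$, each by $O(s_0)$. By \eqref{intervals}, the total variation distance between the laws of $q$ and $q_s$ is $O(s_0\Theta^{r+4d})=O(\varepsilon)$. Taking expectations in \eqref{avg} therefore gives $\EE F_W(q)\lesssim\varepsilon$. By \eqref{sumF}, $\PP(q\text{ bad})\lesssim\ell^{-d}\varepsilon=j^{-2}$.
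\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spacing}]
First take $m=1$, $\alpha=3d$ and $\beta=4d$. By \eqref{bern}, the functions which vanish at the center of $B$ satisfy $\sup_B|u|\lesssim\ell R^{1+d}\|u\|$, which implies \eqref{lowrank}. Here $\delta\ge R^{-4dr-C_d}$. By the Borel--Cantelli lemma, (S1) holds almost surely for all large $j$.

Next take $m=m_j=\lfloor R^{1/9}\rfloor$, $\alpha=1-4\kappa$ and $\beta=1-2\kappa$. The ball $B$ has an $R^{-1-4\kappa}$-net of $O(R^{8\kappa d})=O(R^{1/10})$ points. Require all derivatives of $u$ of order less than $s=40d^2$ to vanish at these points. For large $j$, this is at most $m$ conditions. By Taylor's formula and \eqref{bern},
\[
\sup_B|u|\lesssim R^{-(1+4\kappa)s}R^{s+d}\|u\|=R^{-d}\|u\|.
\]
So the lemma applies, with $\delta\ge R^{-(1-2\kappa)r-C_d}$. This is much larger than $R^{-(1-\kappa)r}$, because $r\ge r_0(d)$. Almost surely, $\log\lambda_{j+m_j}-\log\lambda_j\ge\delta$ for all large $j$. Use this at the indices $j$ and $j-m_j$. It shows that at most $2m_j$ indices are counted in (S2), and $2m_j<\lfloor h^{-1/8}\rfloor$ for large $j$.
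\end{proof}

\section{Proof of Theorem \ref{thm:UC}; unique continuation}\label{sec:UC}

\subsection{Propagation of smallness}

\begin{Proposition}\label{prop:small}
Let $U$ be open, let $\cK\subset U'\cap\Omega$ be compact, and fix $A\ge48dr$. On a sufficiently small box, almost surely and for all large $j$,
\[
\|\phi_j\|_U\le R^{-A}\quad\Longrightarrow\quad\|\phi_j\|_{\cK}\le R^{-A/4}.
\]
\end{Proposition}

\begin{proof}
Put $\eta=R^{-A}$ and $\Lambda=R^{15dr}$. Fix $i$ with $\mu_i\le R^4$, and freeze all variables except $s=X_i\in I_i$. By \eqref{intervals}, $|I_i|\ge\Lambda^{-1}$ for large $j$. Let $S$ be the set of $s\in I_i$ for which $\lambda_j$ satisfies (S1) and
\[
\|\phi_j\|_U\le\eta,\qquad\|\partial_{e_i}\phi_j\|_U\ge\eta^{1/3}.
\]
Let $s_1\in S$. We have $\|e_i\|_\infty\lesssim R^{4d}$. So by \eqref{cauchy}, $\phi_j$ can be chosen smoothly on $|s-s_1|\le\Lambda^{-1}$, with $\|\partial_{e_i}^2\phi_j\|\le\Lambda$. Taylor's formula gives
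\[
\|\phi_j(s)\|_U\ge\tfrac12\eta^{1/3}|s-s_1|-\eta\qquad\text{for }|s-s_1|\le\eta^{1/3}/\Lambda.
\]
Hence $S$ meets each interval of length $\eta^{1/3}/\Lambda$ in a set of measure at most $8\eta^{2/3}$. At most $2|I_i|\Lambda\eta^{-1/3}$ such intervals cover $I_i$. Therefore
\[
\PP(X_i\in S)\le16\Lambda\eta^{1/3}\le16R^{-dr}.
\]
There are $O(R^{4d})$ indices $i$, and $\sum_jR^{4d-dr}=\sum_jj^{4-r}<\infty$.

Now apply the Borel--Cantelli lemma and Proposition \ref{prop:spacing}. Almost surely and for all large $j$, the eigenvalue $\lambda_j$ is well spaced, and $\|\phi_j\|_U\le\eta$ implies $\|\partial_{e_i}\phi_j\|_U<\eta^{1/3}$ for all $\mu_i\le R^4$. Since $h^{-3}\le R^4$, Proposition \ref{prop:scatter} then gives
\[
\sup_{\cK}|\phi_j|\lesssim R^{6d-A/3}=o(R^{-A/4}).\qedhere
\]
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:UC}]
Since $M$ has a countable base, it suffices to treat one nonempty open set $U$. Localize near $q_*$ as in Section \ref{sec:random}, and let $\cK_0\subset\Omega$ be as in \eqref{mass}.

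By Lemma \ref{lem:geom}, $U_1=U'\cap\Omega$ is open and dense in $\Omega$, and therefore $\cK_0\subset U_1'$. The open sets $V'$, for $V$ open with $\overline V\subset U_1$, increase with $V$ and cover $U_1'$. By compactness we can choose $V$ so that
\[
\overline V\subset U'\cap\Omega,\qquad\cK_0\subset V'\cap\Omega.
\]
Apply Proposition \ref{prop:small} to $(U,\overline V)$ with $A=192dr$, and to $(V,\cK_0)$ with $A=48dr$. Almost surely and for all large $j$,
\[
\|\phi_j\|_U\le R^{-192dr}\ \Longrightarrow\ \|\phi_j\|_V\le R^{-48dr}\ \Longrightarrow\ \|\phi_j\|_{\cK_0}\le R^{-12dr}.
\]
The last inequality contradicts \eqref{mass}. Hence $\|\phi_j\|_U>R^{-192dr}$ for all large $j$.

Let $\omega$ be large, and let $\lambda_j$ be an eigenvalue closest to $\omega^2$. Then $R\approx\omega$. Write $u=z\phi_j+u^\perp$, where $\int nu^\perp\phi_j=0$. By (S1),
\[
\|u^\perp\|\lesssim\omega^{5dr}\|(\Delta+\omega^2n)u\|,
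\]
while the lower bound for $\phi_j$ gives $|z|\lesssim\omega^{192dr}(\|u\|_U+\|u^\perp\|)$. This proves \eqref{UC} for large $\omega$. If \eqref{UC} failed on a bounded range of $\omega$, compactness would produce a nonzero mode vanishing on $U$. This is excluded by the classical unique continuation theorem \cite{Aronszajn}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:defect}]
Work on the torus of Definition \ref{def:ae}, and put $X=\sum X_ie_i$. Let $0\le\psi\le1$ be smooth, equal to $1$ on $D$, and supported where $\chi=1$. For a large constant $L$, the function
\[
\widetilde n=\psi\,(n_{\rm per}+q_0)+(1-\psi)L+X
\]
agrees with $n$ on $D$, and is positive whenever $n$ is. Theorem \ref{thm:UC}, with cutoff identically $1$, applies to $\widetilde n$. Use \eqref{UC} for $\zeta u$, where $\zeta\in C_c^\infty(D)$ equals $1$ near $\cK$ and $U$ is disjoint from $D$. It remains to note that, by Caccioppoli's inequality,
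\[
\|[\Delta,\zeta]u\|\lesssim\omega\|u\|_{D\setminus\cK}+\|(\Delta+\omega^2n)u\|_D.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:damped}]
Let $(-\Delta-\omega^2n+i\omega b)u=f$, with $\omega$ real and $|\omega|\ge1$. Pairing with $u$ and taking imaginary parts gives $|\omega|\,\|b^{1/2}u\|^2\le\|f\|\|u\|$. Apply \eqref{UC} with a set $U$ on which $b\ge c>0$:
\[
\|u\|\lesssim|\omega|^N\big(\|f\|+|\omega|^{1/2}\|f\|^{1/2}\|u\|^{1/2}\big),\qquad\text{so}\quad\|u\|\lesssim|\omega|^{2N+1}\|f\|.
\]
We now use the Borichev--Tomilov theorem \cite{BT} in the form given in \cite[Proposition 2.4]{AL}. It states that, if no mode is annihilated by the damping, a bound $O(|\omega|^{1/\alpha-1})$ for this resolvent is equivalent to decay of the square root of the energy at the rate $t^{-\alpha}$, for data in the domain of the generator. Here $1/\alpha=2N+2$.
\end{proof}

\section{Proof of Theorem \ref{thm:decay}; resonances and energy decay}\label{sec:decay}

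Let $\supp\chi\subset B_\rho$, and let $\cR_0(\omega)$ be the free outgoing resolvent. We use some standard consequences of the Hankel function formula for its kernel. As maps from $L^2(B)$ to $H^1(B)$, for any ball $B$,
\begin{equation}\label{free}
\begin{aligned}
\|\cR_0(\omega)\|+\|\partial_\omega\cR_0(\omega)\|&\lesssim|\omega|^d&&\text{for }|\Re\omega|\ge1,\ |\Im\omega|\le1,\\
\|\cR_0(\omega)\|+\|\omega\,\partial_\omega\cR_0(\omega)\|&\lesssim1+\big|\log|\omega|\big|&&\text{for real $\omega$ with }0<|\omega|\le1.
\end{aligned}
\end{equation}

\subsection{Estimates inside and outside the defect}

Fix $q_0$. On the torus $\RR^d/(8\rho\ZZ)^d$, choose a smooth $\chi_1\ge0$ which vanishes exactly on $\overline{B_{3\rho}}$. Take it so small that $\chi_1|q|<1$ for all $q$ in the support of the law. Every straight line leaves this ball, so $\chi+\chi_1$ satisfies \eqref{G}. Also $1+(\chi+\chi_1)q$ agrees with $n$ on $B_{3\rho}$, and is positive whenever $n$ is. Apply Theorem \ref{thm:UC} with $U$ the complement of $\overline{B_{3\rho}}$. Almost surely on the event $n>0$,
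\begin{equation}\label{inside}
\|v\|\lesssim\omega^N\|(\Delta+\omega^2n)v\|\qquad\text{for $\omega\ge1$ and $v\in H^2(\RR^d)$ supported in $B_{3\rho}$.}
\end{equation}
The rest of the proof is deterministic. Let $Z=\{2\rho<|x|<3\rho\}$. The following is a version of an estimate in \cite{Burq}.

\begin{Lemma}\label{lem:outside}
If $F\in L^2(B_\rho)$, $\omega\ge1$ and $u=\cR_0(\omega)F$, then
\[
\|u\|_Z\lesssim\omega^d\,|\Im\langle u,F\rangle|^{1/2}+O(\omega^{-\infty})\|F\|.
\]
\end{Lemma}

\begin{proof}
Let $u_\pm=\cR_0(\pm\omega)F$. With a constant $c>0$,
\[
u_+(x)-u_-(x)=ic\,\omega^{d-2}\int_{S^{d-1}}e^{i\omega\theta\cdot x}\widehat F(\omega\theta)\,d\theta.
\]
Pairing with $F$ shows that $|\Im\langle u,F\rangle|\approx\omega^{d-2}\int|\widehat F(\omega\theta)|^2d\theta$. Hence
\[
\|u_+-u_-\|_\infty\lesssim\omega^d|\Im\langle u,F\rangle|^{1/2}.
\]
Let $\zeta\in C_c^\infty(\{|x|>\rho\})$ equal $1$ on $Z$. For $x\in\supp\zeta$ and $y\in B_\rho$, the kernel of $\cR_0(\pm\omega)$ is $e^{\pm i\omega|x-y|}$ times an amplitude all of whose $x$-derivatives are $O(\omega^d)$. The points $(x,\xi)=(x,(x-y)/|x-y|)$ lie in a compact subset of $\{x\cdot\xi>0\}$. Choose $a\in C_c^\infty(\{x\cdot\xi>0\})$ equal to $1$ near this subset, and put $h=1/\omega$. By nonstationary phase, both $(1-\Op(a))\zeta u_+$ and $\Op(a)\zeta u_-$ are $O(\omega^{-\infty})\|F\|$ in $L^2$. Thus
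\[
\zeta u=\Op(a)\zeta(u_+-u_-)+O(\omega^{-\infty})\|F\|.\qedhere
\]
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
We may assume that $B\supset B_\rho$. On $L^2(B)$,
\begin{equation}\label{LS}
\cR(\omega)=\cR_0(\omega)T(\omega)^{-1},\qquad T(\omega)=I-\omega^2(n-1)\cR_0(\omega),
\end{equation}
and resonances occur only where $T(\omega)$ is not invertible. The operator $T(\omega)-I$ is compact. By Rellich's uniqueness theorem and unique continuation, $T(\omega)$ is invertible for real $\omega\ne0$. By \eqref{free}, $T(\omega)\to I$ as $\omega\to0$. So $T^{-1}$ is bounded on bounded subsets of $\RR\setminus\{0\}$.

\medskip\noindent\emph{Parts 1 and 2.}
First let $B=B_\rho$, let $\omega$ be large, and let $T(\omega)F=f$. Then $u=\cR_0(\omega)F$ satisfies
\[
(-\Delta-\omega^2n)u=f,\qquad F=f+\omega^2(n-1)u,\qquad\Im\langle u,F\rangle=\Im\langle u,f\rangle.
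\]
Apply \eqref{inside} to $\zeta u$, where $\zeta\in C_c^\infty(B_{3\rho})$ equals $1$ near $\overline{B_{2\rho}}$. Caccioppoli's inequality and Lemma \ref{lem:outside} give
\begin{align*}
\|u\|_{B_\rho}&\lesssim\omega^N\big(\|f\|+\omega\|u\|_Z\big)\\
&\lesssim\omega^N\|f\|+\omega^{N+d+1}\|f\|^{1/2}\|u\|_{B_\rho}^{1/2}+O(\omega^{-\infty})\|u\|_{B_\rho}.
\end{align*}
Hence $\|u\|_{B_\rho}\lesssim\omega^{2N+2d+2}\|f\|$. Using complex conjugation for negative $\omega$, we conclude that
\begin{equation}\label{Tinv}
\|T(\omega)^{-1}\|\lesssim|\omega|^{2N+2d+4},\qquad\omega\in\RR,\ |\omega|\ge1.
\end{equation}
For a larger ball, $T$ is block triangular on $L^2(B_\rho)\oplus L^2(B\setminus B_\rho)$, and its second diagonal block is the identity. So \eqref{Tinv} holds with the exponent increased by $d+2$. Part 1 follows from \eqref{LS} and \eqref{free}. Since $\|\partial_\omega T\|\lesssim|\omega|^{d+2}$ in the complex region of \eqref{free}, a Neumann series about $\Re\omega$ gives Part 2.

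\medskip\noindent\emph{Part 3.}
The operator $L=-n^{-1}\Delta$ is nonnegative and self-adjoint on $L^2(n\,dx)$, with trivial kernel. Its resolvent is $(L-\omega^2)^{-1}=\cR(\omega)n$. For $f$ supported in $B$ and $\varphi\in C_c^\infty(0,\infty)$, Stone's formula reads
\begin{equation}\label{stone}
\varphi(\sqrt L)f=\frac1{\pi i}\int_0^\infty\varphi(\omega)\big(\cR(\omega)-\cR(-\omega)\big)(nf)\,\omega\,d\omega\qquad\text{on }B.
\end{equation}
Normalize the data in $H^2\times H^1$, and write
\[
u(t)=\cos(t\sqrt L)\,u_0+\frac{\sin(t\sqrt L)}{\sqrt L}\,u_1.
\]
Let $\Lambda\ge2$. Using smooth functions of $\sqrt L$ with derivatives $O(\Lambda)$, split $u$ into three parts, with frequencies in $[0,2/\Lambda]$, $[1/\Lambda,2\Lambda]$ and $[\Lambda,\infty)$.

The conserved energy of the high-frequency part is $O(\Lambda^{-2})$, by the regularity of the data. By \eqref{free}, \eqref{LS} and \eqref{stone}, the conserved energy of the low-frequency part is at most a constant times
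\[
\int_0^{2/\Lambda}\omega\,(1+|\log\omega|)\,d\omega\lesssim\Lambda^{-1}.
\]
In the middle range, \eqref{free}, \eqref{LS} and \eqref{Tinv} show that $\cR(\pm\omega)$ and its derivative are $O(\Lambda^{C_dr})$ as maps from $L^2(B)$ to $H^1(B)$. One integration by parts in \eqref{stone}, against $e^{\pm it\omega}$, bounds the energy of the middle part in $B$ by $C\Lambda^{C_dr}t^{-2}$.

Altogether, the energy in $B$ is $O(\Lambda^{-1}+\Lambda^{C_dr}t^{-2})$. For large $|t|$, choose $\Lambda=|t|^{1/N_1}$, where $N_1$ is $r$ times a sufficiently large constant depending only on $d$. For bounded $t$, use conservation of energy. This proves Part 3.
\end{proof}

\appendix

\section{Propagation with $C^r$ coefficients: proof of Lemma \ref{lem:prop}}\label{app}

We use two facts. First, the $L^2$ bounds for semiclassical operators, and the expansions of products and commutators up to $O(h^2)$, involve only $C_d$ derivatives of the symbols \cite[Chapters 4 and 14]{Zworski}. They therefore apply uniformly to symbols bounded in $C^{r-2}$.

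Second, if $a_1,a_2\in C_c^\infty(T^*M)$ and $a_2=1$ near $\supp a_1$, then
\begin{equation}\label{disjoint}
\|\Op(a_1)\,P\,(1-\Op(a_2))\|_{L^2\to L^2}\lesssim h^{r-d}.
\end{equation}
Indeed, the contribution of $h^2\Delta$ is $O(h^\infty)$. By a partition of unity, $n$ is a finite sum of terms of the form $\zeta(x)\int m(\theta)e^{i\theta\cdot x}d\theta$ in charts, with $\zeta\in C_c^\infty$ and $|m(\theta)|\lesssim(1+|\theta|)^{-r}$. For fixed $\varepsilon>0$, the integral over $|\theta|>\varepsilon/h$ is $O(h^{r-d})$ in $L^\infty$. Moving $e^{i\theta\cdot x}$ past an operator translates its symbol by $h\theta$ in the fiber. If $|h\theta|\le\varepsilon$ and $\varepsilon$ is small, the supports of the translated $a_1$ and of $1-a_2$ remain uniformly separated. So these $\theta$ contribute $O(h^\infty)$, which proves \eqref{disjoint}.

Let $a\in C_c^\infty(\cO)$, where $\cO=\cO(U,Y)$. After a partition of unity, we may assume that a single time $T$ works for all points of $\supp a$. The compact set swept out by $\supp a$ between times $0$ and $T$ lies in $\cO$. Choose $a_1,a_2\in C_c^\infty(\cO)$, with $a_1=1$ near this set and $a_2=1$ near $\supp a_1$. Choose an open set $U_0\Subset U$ such that $\Phi_T(\supp a)$ lies over $U_0$. The stated properties of $a_1$ and $U_0$ persist for the flow of any $n$ close to $n_*$.

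For this flow, put $A_t=\Op(a\circ\Phi_{-t})$. By the first fact,
\[
\partial_tA_t+\tfrac ih[P,A_t]=O(h),\qquad A_tP=A_t\Op(a_1)P+O(h^2),\qquad\|A_Tv\|\lesssim\|v\|_{U_0}+h\|v\|.
\]
Integrating the derivative of $e^{itP/h}A_tv$ from $0$ to $T$ gives
\[
\|\Op(a)v\|\lesssim\|v\|_{U_0}+h^{-1}\|\Op(a_1)Pv\|+h\|v\|.
\]
Apply this with $\Op(a_2)v$ in place of $v$. We have $\Op(a)\Op(a_2)=\Op(a)+O(h^\infty)$, and $a_1$ is supported over $Y$. Pseudolocality and \eqref{disjoint} therefore give
\[
\|\Op(a)v\|\lesssim\|v\|_U+h^{-1}\|Pv\|_Y+h^{r-d-1}\|v\|+h\|\Op(a_2)v\|.
\]
The symbol $a_2$ again belongs to $C_c^\infty(\cO)$. Iterating $r$ times proves \eqref{prop}. Only finitely many symbols occur, so one neighborhood of $n_*$ serves for all of them.

Finally, if every ray meets $U$, then $\{p=0\}\subset\cO(U,M)$. Take $a\in C_c^\infty(\cO(U,M))$ equal to $1$ near $\{p=0\}$. The parametrix with symbol $(1-a)/p$ gives
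\[
\|(1-\Op(a))v\|\lesssim\|Pv\|+h\|v\|.
\]
Add \eqref{prop} and absorb the small multiples of $\|v\|$. This proves \eqref{control}.\qed

\end{document}
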